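\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Constant Levi curvature]{Convex Hypersurfaces with Constant Levi Curvature are Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth bounded convex domain in $\C^{m+1}$ is a ball if one of the Levi curvatures of its boundary is constant. This settles the Alexandrov problem for the Levi curvatures among convex domains, in every dimension and with no symmetry assumption. The proof applies the maximum principle to a tensor suggested by the model case. In $\C^2$ we also obtain a result for nonconvex domains. Some open problems are listed at the end.
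\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a smooth bounded domain in Euclidean space whose boundary has constant mean curvature. Then $\Omega$ is a ball. This goes back to Liebmann \cite{Li} for convex domains and is due to Alexandrov \cite{Al} in general. If the principal curvatures $\lambda_i$ are positive, there is a very short proof. At a point where the smallest of them attains its minimum $\lambda$, Simons' identity \cite{S} gives
\[
0\le\lambda\sum_i\lambda_i(\lambda-\lambda_i).
\]
Hence this point is umbilic, and then so is every other point.

The question has a natural counterpart in CR geometry. Let $\Omega\subset\C^{m+1}$, $m\ge1$, and let $M=\partial\Omega$. The Levi form of $M$ is the Hermitian part of the second fundamental form restricted to the complex tangent space. If $\kappa_1,\dots,\kappa_m$ are its eigenvalues, the \emph{Levi curvatures} are
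\[
K_k=\binom mk^{-1}\sigma_k(\kappa_1,\dots,\kappa_m),\qquad 1\le k\le m;
\]
see \cite{ML}. They all equal $1$ on the unit sphere. The Alexandrov problem for the Levi curvatures asks whether $\Omega$ must be a ball when some $K_k$ is constant. The usual tools are missing. Reflections in real hyperplanes do not preserve $K_k$, the Minkowski formulas acquire error terms, and the equation is not elliptic in the characteristic direction. Hounie and Lanconelli gave an answer under a symmetry assumption.

\begin{theorem}[\cite{HL1}]
A smooth bounded Reinhardt domain in $\C^2$ whose boundary has constant Levi curvature is a ball.
\end{theorem}

They treated a class of Reinhardt domains in higher dimensions in \cite{HL2}. Martino and Tralli \cite{MT} proved a Jellett type theorem which applies to star-shaped circular domains in $\C^2$. Other results put a second condition on the curvature. Klingenberg \cite{K} assumes that the characteristic direction is principal, Monti and Morbidelli \cite{MoM} that $M$ is Levi umbilical, and Martino and Montanari \cite{MaM} that $M$ is star-shaped with mean curvature bounded above by the Levi curvature. To our knowledge the analogue of Liebmann's theorem has remained open, even for strictly convex domains in $\C^2$. We prove it for all $m$ and $k$.

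\begin{theorem}\label{main}
Let $\Omega\subset\C^{m+1}$ be a bounded convex domain with smooth boundary. If $K_k$ is constant on $\partial\Omega$ for some $1\le k\le m$, then $\Omega$ is a ball.
\end{theorem}

Our guide is Wang's treatment \cite{W} of the uniqueness theorems of Obata and Jerison--Lee \cite{JL}. He lists the identities satisfied by the model solutions and combines them into a quantity to which the maximum principle or the divergence theorem applies. In the CR case he needs three tensors of second order, and the combination must eliminate the second derivative in the Reeb direction, which the equation does not control. The same features appear here. The quantity that works is
\begin{equation}\label{S}
S_\mu=h-\mu g-\frac{\mu(1-\mu)}3\,\theta\otimes\theta,\qquad 0\le\mu\le1,
\end{equation}
where $g$ is the induced metric, $h$ is the second fundamental form and $\theta$ is the unit $1$-form annihilating the complex tangent space. Convexity means $S_0\ge0$, and we show that this improves to $S_1\ge0$.

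A divergence identity in the spirit of \cite{JL,W} gives a complementary result, in which convexity is replaced by a quantitative form of star-shapedness.

\begin{theorem}\label{star}
Let $\Omega\subset\C^2$ be a smooth bounded domain with outer unit normal $\nu$. If $K_1=1$ and $\ip x\nu\ge1/2$ on $\partial\Omega$, then $\Omega$ is a ball.
\end{theorem}

We do not settle the problem for arbitrary domains. The lack of reflections also affects the complex Monge--Amp\`ere equation; see \cite{CM,DWZ} for recent symmetry results in that setting.

Section 2 fixes the notation and describes the model case. In Section 3 we differentiate the equation. Theorems \ref{main} and \ref{star} are proved in Sections 4 and 5, and Section 6 contains some questions.

\section{The model case}

Let $J$ be the complex structure and $D$ the flat connection of $\C^{m+1}$. Let $\nabla$ be the Levi-Civita connection of $M$. We identify symmetric endomorphisms with bilinear forms, so that $hY=D_Y\nu$. By the Codazzi equation $\nabla h$ is a symmetric $3$-tensor. Set
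\[
T=J\nu,\qquad\theta=\ip T\cdot,\qquad H=\ker\theta\subset TM,
\]
and write $Y_H$ for the component in $H$ of a tangent vector $Y$. Then
\begin{equation}\label{dT}
\nabla_YT=J(hY)_H.
\end{equation}
We decompose $h$ as
\[
hX=AX+\ip bXT\quad(X\in H),\qquad hT=b+cT,
\]
where $b\in H$ and $A$ is a symmetric endomorphism of $H$. Further
\[
A=L+B,\qquad L=\tfrac12(A-JAJ),\qquad B=\tfrac12(A+JAJ).
\]
The Levi form $L$ is Hermitian, i.e.\ it is symmetric and commutes with $J$, while $B$ anticommutes with $J$. Thus $AJ=J(L-B)$. Traces of endomorphisms of $H$ are always real traces. We often use that an endomorphism anticommuting with $J$ has trace zero.

On the unit sphere
\[
B=0,\qquad L=1,\qquad b=0,\qquad c=1.
\]
The first three identities correspond to the three tensor equations on the CR sphere in \cite{W}, and the last to the identity for the second Reeb derivative. The last follows from the others.

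\begin{lemma}\label{model}
If $A=1$ and $b=0$ on $M$, then $M$ is a unit sphere.
\end{lemma}

\begin{proof}
We have $h=g+(c-1)\theta\otimes\theta$. For $X,Z\in H$ this gives $\nabla_Th(X,Z)=0$ and, by (\ref{dT}), $\nabla_Xh(T,Z)=(c-1)\ip{JX}Z$. The two expressions are equal, so $c=1$ and $h=g$.
\end{proof}

There is a second, noncompact model. The tube $\{|\operatorname{Im}z|=1/2\}$ is convex and also has $L=1$, but its smallest principal curvature is zero. The inequalities $S_\mu\ge0$ interpolate between the sharp lower bounds for $h$ on the tube and on the sphere. The coefficient $1/3$ in (\ref{S}) is explained in Remark \ref{why}.

\section{Differentiating the equation}

In this section and the next, $M$ is as in Theorem \ref{main}. At a point farthest from the origin $h>0$, so after scaling we may assume $K_k=1$.

At a given point let $\kappa_1\ge\dots\ge\kappa_m\ge0$ be the eigenvalues of $L$. Choose an orthonormal basis $e_1,\dots,e_{2m}$ of $H$ with $Le_i=\kappa_ie_i$ and $e_{m+i}=Je_i$ for $i\le m$. Complex indices refer to $Z_i=(e_i-\sqrt{-1}Je_i)/\sqrt2$. Define a Hermitian endomorphism $F$ and a quadratic form $Q$ by requiring, for Hermitian $P$,
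\[
\sigma_k(L+sP)=\sigma_k(L)\Big(1+ks\tr FP-\frac k2s^2Q(P)+O(s^3)\Big).
\]
Then $F$ commutes with $L$ and has eigenvalues $F_i=\sigma_{k-1}(\kappa|i)/(2k\sigma_k)$, where $(\kappa|i)$ means that $\kappa_i$ is omitted.

\begin{lemma}\label{alg}
\begin{enumerate}
\item[(a)] $\tr FL=1$, $\tr F\ge1$ and $\tr FL^2\ge1$.
\item[(b)] $0<F_1\le\dots\le F_m$ and $F_1\kappa_1\ge\dots\ge F_m\kappa_m$. In particular $F_1\kappa_1\ge\frac1{2m}\ge F_m\kappa_m$.
\item[(c)] If $\tr FP=0$, then $Q(P)\ge4\sum_{\kappa_i<\kappa_1}\frac{F_i-F_1}{\kappa_1-\kappa_i}|P_{i\bar1}|^2$.
\item[(d)] There is $\delta>0$ such that $Q(P)\le2\tr\big(FP(L+\delta)^{-1}P\big)$ at every point of $M$ and for every Hermitian $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Euler's identity gives $\tr FL=1$. We have $\tr F=K_{k-1}$ and $k\tr FL^2=mK_1-(m-k)K_{k+1}$, with $K_0=1$ and $K_{m+1}=0$. So (a) follows from Maclaurin's inequalities.

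At least $k$ of the $\kappa_i$ are positive, hence $F_i>0$. The rest of (b) follows from
\[
2k\sigma_k(F_i-F_l)=(\kappa_l-\kappa_i)\sigma_{k-2}(\kappa|il),\qquad 2k\sigma_kF_i\kappa_i=\sigma_k-\sigma_k(\kappa|i).
\]

For (c) we use
\[
k\sigma_kQ(P)=\sum_{i\ne l}\sigma_{k-2}(\kappa|il)\big(|P_{i\bar l}|^2-P_{i\bar i}P_{l\bar l}\big).
\]
When $\tr FP=0$, the diagonal entries contribute a nonnegative amount because $\sigma_k^{1/k}$ is concave on the G\aa rding cone \cite{CNS}. Of the other terms we keep those with $i=1$ or $l=1$.

For (d), let $L_\delta=L+\delta>0$ and $R=L_\delta^{-1/2}PL_\delta^{-1/2}$. In a basis diagonalizing $R$, the function $s\mapsto\sigma_k(L_\delta^{1/2}e^{sR}L_\delta^{1/2})$ is a sum of exponentials whose coefficients are principal minors of $L_\delta$. It is therefore convex, which at $s=0$ means
\[
-d^2\sigma_k|_{L_\delta}(P,P)\le d\sigma_k|_{L_\delta}(PL_\delta^{-1}P).
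\]
The derivatives of $\sigma_k$ at $L_\delta$ and at $L$ differ by $O(\delta)$. Since $M$ is compact, $F$ is uniformly positive and $|P|^2\le C\tr(FPL_\delta^{-1}P)$ for $\delta\le1$. Hence $Q(P)\le(1+C'\delta)\tr(FPL_\delta^{-1}P)$, and (d) follows.
\end{proof}

Orthogonal projection of $D$ defines a metric connection on $H$ for which $J$ is parallel. A section $X$ of $H$ is parallel along a curve with velocity $Y$ exactly when $\nabla_YX=h(Y,JX)T$. We write $A_{,Y}$ and $A_{,YY}$ for the first and second derivatives of $A$ in this connection along the geodesic of $M$ with velocity $Y$, and similarly for $L$.

For such an $X$ along a geodesic, put $\alpha=h(Y,JX)$. Then
\[
\nabla_Y\nabla_YX=\big(\nabla h(Y,Y,JX)-h(Y,X)h(Y,T)\big)T+\alpha J(hY)_H.
\]
Therefore, for $Y\in TM$ and $X,Z\in H$,
\begin{align}
A_{,Y}(X,Z)={}&\nabla h(Y,X,Z)+h(Y,JX)\ip bZ+h(Y,JZ)\ip bX,\label{A1}\\
A_{,YY}(X,X)={}&\nabla^2_{Y,Y}h(X,X)+4\alpha\nabla h(Y,T,X)+2c\alpha^2+2\alpha\ip{AX}{J(hY)_H}\label{A2}\\
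&+2\ip bX\big(\nabla h(Y,Y,JX)-h(Y,X)h(Y,T)\big).\notag
\end{align}
Differentiating $K_k=1$ twice gives
\begin{equation}\label{eq}
\tr FA_{,Y}=\tr FL_{,Y}=0,\qquad\tr FA_{,YY}=\tr FL_{,YY}=Q(L_{,Y}).
\end{equation}

Put $\ip XZ_F=\ip{FX}Z$ and $X_a=F^{1/2}e_a$, so that $\sum_a\ip{X_a}ZX_a=FZ$. Let
\[
U=JFb,\qquad N=\sum_a|hX_a|^2=\tr FA^2+|b|_F^2,\qquad\cL=\sum_a\nabla^2_{X_a,X_a}+2\nabla_U.
\]
Note that $\tr FA^2=\tr FL^2+\tr FB^2\ge1$. For the tensor $A$ we set $\cL A=\sum_aA_{,X_aX_a}+2A_{,U}$, and likewise for $L$. By (\ref{A1}) and (\ref{eq}),
\begin{equation}\label{div}
\sum_a\nabla h(X_a,X_a,Y)=-2h(U,Y).
\end{equation}

\begin{lemma}\label{id}
We have $\cL T=hFb-NT$. For $Y\in TM$ and $\zeta=(hY)_H$,
\begin{align*}
(\cL h)(Y,Y)={}&Q(L_{,Y})+4\nabla h(Y,T,FJ\zeta)+2\ip{AJ\zeta}{J\zeta}_F-2c|\zeta|_F^2\\
&+2h(Y,T)\ip b\zeta_F+|hY|^2-Nh(Y,Y).
\end{align*}
\end{lemma}

\begin{proof}
Write (\ref{dT}) as $\nabla_XT=JhX+h(X,T)\nu$. Differentiating along a geodesic gives
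\[
\nabla^2_{X,X}T=J\big((\nabla_Xh)X\big)_H-|hX|^2T+h(X,T)hX.
\]
We sum over $X=X_a$. By (\ref{div}) the first term cancels $2\nabla_UT$, which proves the first formula.

Next we sum (\ref{A2}) over $X=X_a$, noting that $\alpha=-\ip{J\zeta}{X_a}$. By (\ref{eq}),
\begin{align*}
Q(L_{,Y})={}&\sum_a\nabla^2_{Y,Y}h(X_a,X_a)-4\nabla h(Y,T,FJ\zeta)+2c|\zeta|_F^2\\
&-2\ip{AJ\zeta}{J\zeta}_F+2\nabla h(Y,Y,U)-2h(Y,T)\ip b\zeta_F.
\end{align*}
The Gauss and Codazzi equations give Simons' identity
\[
\nabla^2_{X,X}h(Y,Y)=\nabla^2_{Y,Y}h(X,X)+h(X,X)|hY|^2-|hX|^2h(Y,Y).
\]
Since $\sum_ah(X_a,X_a)=1$, the second formula follows.
\end{proof}

In the corresponding formula for the Levi form, the terms involving $c$ and $\nabla_Th$ cancel.

\begin{lemma}\label{idL}
Let $v\in H$ be a unit vector with $Lv=\kappa v$. Set $w=Jv$ and $p=Bv$. Then
\begin{align*}
2(\cL L)(v,v)={}&Q(L_{,v})+Q(L_{,w})+2|p|^2-8\ip{(\kappa-L)p}p_F\\
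&+\ip bv^2+\ip bw^2+2\kappa(\kappa-N).
\end{align*}
\end{lemma}

\begin{proof}
Sum (\ref{A2}) with $X=v$ over $Y=X_a$, and add $2A_{,U}(v,v)$ computed from (\ref{A1}). The terms containing $\ip bv\,h(U,w)$ cancel by (\ref{div}), and we obtain
\begin{align*}
(\cL A)(v,v)={}&(\cL h)(v,v)+4\nabla h(FAw,T,v)+2c|Aw|_F^2\\
&+2\ip{Av}{JAFAw}-2\ip bv\ip b{Av}_F.
\end{align*}
We insert Lemma \ref{id} with $Y=v$ and $\zeta=Av$. From $AJ=J(L-B)$ we get $JAv+Aw=2\kappa w$ and
\[
\ip{AJAv}{JAv}_F+\ip{Av}{JAFAw}=2\ip{(L-B)Av}{Bv}_F.
\]
Thus
\begin{align*}
(\cL A)(v,v)={}&Q(L_{,v})+8\kappa\nabla h(T,v,Fw)+2c\big(|Aw|_F^2-|Av|_F^2\big)\\
&+4\ip{(L-B)Av}{Bv}_F+|Av|^2+\ip bv^2-NA(v,v).
\end{align*}
Add the same formula with $(v,w)$ replaced by $(w,-v)$. The left side becomes $2(\cL L)(v,v)$. The terms with $c$ cancel. So do those with $\nabla h$, because $F$ is scalar on the span of $v$ and $w$. The fourth terms add up to
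\[
4\ip{(L-B)(L+B)v-(L+B)(L-B)v}p_F=8\ip{(L-\kappa)p}p_F.
\]
Finally $|Av|^2+|Aw|^2=2\kappa^2+2|p|^2$ and $A(v,v)+A(w,w)=2\kappa$.
\end{proof}

\section{Applying the maximum principle}

Suppose $A\ge\mu$. Conjugating by $J$ gives $L-B\ge\mu$ as well. Hence $\pm B\le L-\mu$, and by polarization
\begin{equation}\label{CS}
\ip{BX}Z^2\le\ip{(L-\mu)X}X\,\ip{(L-\mu)Z}Z.
\end{equation}
We first show that a lower bound for $A$ yields a good upper bound for $L$.

\begin{lemma}\label{levi}
Suppose $A\ge\mu$ on $M$ for a constant $0<\mu<1$, and set $\Lambda=1-\mu$. Write $\max_M\kappa_1=\mu(1+\eta)$. If $m=1$ or $\Lambda<\frac1{m+2}$, then
\[
\Lambda\ge\frac\eta{1+2\eta}.
\]
\end{lemma}

\begin{proof}
If $m=1$, then $\kappa_1=1$ and $\Lambda=\eta/(1+\eta)$. So assume $\Lambda<\frac1{m+2}$. We work at a point where $\kappa_1$ attains its maximum $\kappa$, and apply Lemma \ref{idL} with $v=e_1$.

\emph{The terms with $p$.} By Lemma \ref{alg}(a),
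\begin{equation}\label{trace}
\tr F(L-\mu)\le\Lambda.
\end{equation}
In particular $2F_1(\kappa-\mu)\le\Lambda$. Since $2F_1\kappa\ge1/m$, we get $\eta/(1+\eta)\le m\Lambda$, and so $\eta<m/2$. Then $4F_i(\kappa-\kappa_i)\le4F_m\kappa_m\eta\le2\eta/m<1$ for all $i$. Therefore
\[
2|p|^2-8\ip{(\kappa-L)p}p_F\ge0.
\]

\emph{The terms with $b$.} Since $\kappa-L\ge0$ on $M$, each form $L_{,Y}$ vanishes on the $\kappa$-eigenspace at our point. Let $b_i=\ip b{Z_i}$. For $i>1$, formula (\ref{A1}) and the symmetry of $\nabla h$ give
\[
L_{i\bar1,1}=L_{1\bar1,i}-\sqrt{-1}\,\kappa b_i=-\sqrt{-1}\,\kappa b_i.
\]
Thus $b_i=0$ if $i>1$ and $\kappa_i=\kappa$. If $\kappa_i<\kappa$, then
\[
d_i:=|L_{i\bar1,v}|^2+|L_{i\bar1,w}|^2\ge\kappa^2|b_i|^2.
\]
Evaluate $\kappa-L$ on $v+sZ$ along a geodesic with velocity $X$, where $v$ and $Z$ are parallel in $H$. The result has a minimum at $s=0$, so
\[
L_{,XX}(v,v)+4L_{,X}(v,Z)-2\ip{(\kappa-L)Z}Z\le0.
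\]
We choose the best $Z$ for $X=v,w$, and $Z=0$ for the other basis vectors. This gives
\[
(\cL L)(v,v)\le-2F_1\sum_{\kappa_i<\kappa}\frac{d_i}{\kappa-\kappa_i}.
\]
Together with Lemma \ref{alg}(c),
\[
Q(L_{,v})+Q(L_{,w})-2(\cL L)(v,v)\ge4\sum_{\kappa_i<\kappa}\frac{F_id_i}{\kappa-\kappa_i}\ge4\kappa\sum_{i>1}F_i|b_i|^2.
\]
Moreover $\ip bv^2+\ip bw^2=2|b_1|^2\ge4\kappa F_1|b_1|^2$. These two lower bounds add up to $2\kappa|b|_F^2$, which is the contribution of $b$ to $2\kappa N$.

\emph{Conclusion.} Lemma \ref{idL} now gives $\kappa\le\tr FL^2+\tr FB^2$, that is,
\[
\tr FL(\kappa-L)\le\tr FB^2.
\]
The left side is at least $\mu\tr F(\kappa-L)\ge\mu(\kappa-1)$. By (\ref{CS}) and (\ref{trace}) the right side is $\sum_a|BX_a|^2\le\mu\eta\Lambda$. Hence $(1-\Lambda)(1+\eta)-1\le\eta\Lambda$, as claimed.
\end{proof}

We come to the main inequality. The device of varying the null vector to first order, so as to exploit the gradient terms, is from Andrews' refinement \cite{An} of Hamilton's maximum principle for tensors.

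\begin{lemma}\label{key}
There is a constant $C$, depending only on $M$, with the following property. Let $\tau\ge0$ be a constant and let $\varphi$ be smooth near $x_0\in M$, with $\mu:=\varphi(x_0)\ge0$. Suppose $S=h-\varphi g-\tau\theta\otimes\theta\ge0$ near $x_0$, and $Se=0$ at $x_0$ for a unit vector $e=v+tT$ with $v\in H$. Then at $x_0$
\[
\cL\varphi\le C|\nabla\varphi|+\Phi(v)+t^2\big((\mu+\tau)^2-(\mu-\tau)N\big),
\]
where
\[
\Phi(v)=-4\mu^2\ip{Bv}v_F-2\tau|(L-B+\mu)v|_F^2-\mu(\tr FA^2-\mu)|v|^2.
\]
\end{lemma}

\begin{proof}
Let $w=Jv$. We have $he=\mu v+(\mu+\tau)tT$, and in particular
\begin{equation}\label{null}
tb=-(A-\mu)v.
\end{equation}
Along a geodesic with velocity $X$, with $e$ and $V$ parallel for $\nabla$, the function $S(e+sV,e+sV)$ has a minimum at $s=0$. Hence $\nabla_XS(e,e)=0$ for all $X$, and for any $V_a\in T_{x_0}M$,
\begin{equation}\label{second}
0\le(\cL S)(e,e)+4\sum_a\nabla_{X_a}S(e,V_a)+2\sum_aS(V_a,V_a).
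\end{equation}
With $\delta$ from Lemma \ref{alg}(d), we choose
\[
P=L_{,e},\qquad G=-(L+\delta)^{-1}P,\qquad V_a=GX_a-\mu\ip w{X_a}T.
\]
The map $G$ commutes with $J$, and the $V_a$ are bounded in terms of $M$ alone. Set $I=\tr(FP(L+\delta)^{-1}P)$ and $\|G\|^2=\sum_a|GX_a|^2$. We compute the three terms of (\ref{second}).

By (\ref{dT}) and Lemma \ref{id},
\[
\cL(\theta\otimes\theta)(e,e)=2\mu t\ip bv_F-2Nt^2+2|Aw|_F^2.
\]
Using Lemma \ref{id} with $Y=e$ and $\zeta=\mu v$, and $Q(P)\le2I$, we obtain
\begin{align}
(\cL S)(e,e)\le{}&-\cL\varphi+2I+4\mu\nabla h(e,T,Fw)+2\mu^2\ip{(A-c)w}w_F\label{T1}\\
&+2\mu^2t\ip bv_F-2\tau|Aw|_F^2+E,\notag
\end{align}
where $E=\mu(\mu-N)|v|^2+t^2\big((\mu+\tau)^2-(\mu-\tau)N\big)$.

For $X\in H$ we have
\[
\nabla_XS(e,V)=\nabla h(e,X,V)-(X\varphi)\ip eV+\tau\ip{Aw}X\theta(V)-\tau t\ip{JAX}V,
\]
and by (\ref{A1})
\[
\nabla h(e,X,GX)=A_{,e}(X,GX)+\mu\ip wX\ip b{GX}+\mu\ip w{GX}\ip bX.
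\]
Here $\sum_aA_{,e}(X_a,GX_a)=\tr FPG=-I$. Also
\[
\sum_a\ip{JAX_a}{V_a}=-\tr\big(P(L+\delta)^{-1}JLF\big)=0,
\]
because $P$ is symmetric and $(L+\delta)^{-1}JLF$ is skew-symmetric. Therefore
\begin{align}
\sum_a\nabla_{X_a}S(e,V_a)={}&-I-\mu\nabla h(e,T,Fw)+\mu\ip b{GFw}+\mu\ip w{GFb}\label{T2}\\
&-\tau\mu\ip{Aw}w_F+O(|\nabla\varphi|).\notag
\end{align}
Finally $\sum_aA(GX_a,GX_a)=\sum_aL(GX_a,GX_a)\le I$, so
\begin{equation}\label{T3}
\sum_aS(V_a,V_a)\le I-\mu\|G\|^2-2\mu\ip b{GFw}+\mu^2(c-\mu-\tau)|w|_F^2.
\end{equation}

Insert (\ref{T1})--(\ref{T3}) in (\ref{second}). All terms containing $I$, $\nabla h$, $c$ or $\ip b{GFw}$ cancel, and we are left with
\begin{align*}
\cL\varphi\le{}&C|\nabla\varphi|+4\mu\ip w{GFb}-2\mu\|G\|^2\\
&+2\mu^2\big(\ip{(A-\mu)w}w_F+t\ip bv_F\big)-2\tau|(A+\mu)w|_F^2+E.
\end{align*}
By (\ref{null}) the expression in the large parentheses equals $-2\ip{Bv}v_F$. Also $(A+\mu)w=J(L-B+\mu)v$. Since $G$ commutes with $J$,
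\[
|v|^2\|G\|^2\ge|G^*v|_F^2+|G^*w|_F^2=2|G^*w|_F^2.
\]
Hence
\[
4\ip w{GFb}\le2\sqrt2\,|v|\,\|G\|\,|b|_F\le2\|G\|^2+|v|^2|b|_F^2.
\]
As $N-|b|_F^2=\tr FA^2$, the lemma follows.
\end{proof}

\begin{remark}\label{why}
The weight in (\ref{S}) comes from the following first order calculation, which is not needed in the proof. Let $m=1$, let $\varphi=1-\Lambda$ be constant, and suppose that $\tau$ and $h-g$ are of order $\Lambda$. Up to $O(\Lambda^2)$, the right side in Lemma \ref{key} is $\Lambda-4\tau$ if $e\in H$ and $3\tau-\Lambda$ if $e=T$. Both are negative when $1/4<\tau/\Lambda<1/3$, whereas the classical choice $\tau=0$ fails.
\end{remark}

To get started we need a constant rank statement, in the spirit of Caffarelli and Friedman \cite{CF}.

\begin{lemma}\label{strict}
We have $h>0$ on $M$.
\end{lemma}

\begin{proof}
Let $\lambda\ge0$ be the smallest principal curvature. By Lemma \ref{key} with $\tau=0$, there is $C_1>0$ such that
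\begin{equation}\label{visc}
\cL\varphi\le C_1(|\nabla\varphi|+\lambda)
\end{equation}
at any point where a smooth function $\varphi$ touches $\lambda$ from below.

The closed set $\Sigma=\{\lambda=0\}$ is not all of $M$. Suppose it is nonempty. For sections $X$ of $H$ we have $\theta([X,JX])=-2L(X,X)$, and $L\ne0$ everywhere. By Chow's theorem, $\Sigma$ cannot be invariant under the flows of all sections of $H$. Bony \cite{B} proved that a closed set is invariant under a smooth vector field if the field is tangent to every exterior ball at its points of contact with the set. Hence there is an open coordinate ball $\mathcal B\subset M\setminus\Sigma$ touching $\Sigma$ at a point $x_1$ where $H$ is not tangent to $\partial\mathcal B$. After shrinking $\mathcal B$, this is the only point of contact.

Let $\rho$ be a defining function of $\mathcal B$, positive inside, and let $\chi=e^{\beta\rho}-1$. On a small closed neighborhood $\mathcal V$ of $x_1$ we have $\sum_a(X_a\rho)^2>0$. So for large $\beta$,
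\[
\cL\chi>C_1(|\nabla\chi|+\chi)\quad\text{on }\mathcal V.
\]
For small $\varepsilon>0$ we have $\lambda\ge\varepsilon\chi$ on $\partial(\mathcal B\cap\mathcal V)$. A negative interior minimum of $\lambda-\varepsilon\chi$ would contradict (\ref{visc}). Thus $\lambda\ge\varepsilon\chi$ on $\mathcal B\cap\mathcal V$, and $\lambda$ grows at least linearly along the inner normal at $x_1$.

On the other hand, extend a null vector of $h$ at $x_1$ to a unit vector field $e$. Then $\lambda\le h(e,e)$, and $h(e,e)$ is smooth, nonnegative and zero at $x_1$. So $\lambda$ grows at most quadratically, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be the largest number in $[0,1]$ such that $S_\mu\ge0$ on $M$. By Lemma \ref{strict}, $\mu>0$. Suppose $\mu<1$, and put $\Lambda=1-\mu$ and $\tau=\mu\Lambda/3$. By maximality $S_\mu$ has a unit null vector $v+tT$ at some point. There Lemma \ref{key}, with $\varphi\equiv\mu$, gives
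\begin{equation}\label{last}
0\le\Phi(v)+t^2\big((\mu+\tau)^2-(\mu-\tau)N\big).
\end{equation}
Since $N\ge1$, the coefficient of $t^2$ is at most
\[
(\mu+\tau)^2-(\mu-\tau)=-\tfrac19\mu\Lambda^2(5+\Lambda)<0.
\]
To reach a contradiction it suffices to show that $\Phi$ is negative definite.

Let $u\in H$ be a unit vector, and define $y$ by $\ip{Bu}u_F=-\mu y|u|_F^2$. If $y\le0$, then $\Phi(u)\le-\mu\Lambda<0$. Assume $y>0$. We have $A\ge\mu$, hence $L\ge\mu$, and the Cauchy--Schwarz inequality and Lemma \ref{alg} give
\begin{gather*}
|(L-B+\mu)u|_F\ge\mu(2+y)|u|_F,\qquad 2m\mu|u|_F^2\le2m\kappa_mF_m\le1,\\
\tr FA^2\ge1+2|Bu|_F^2\ge1+2\mu^2y^2|u|_F^2.
\end{gather*}
Consequently
\[
\Phi(u)\le2\mu^3|u|_F^2\,\Psi,\qquad\Psi=2y-y^2-\frac\Lambda3(2+y)^2-\frac{m\Lambda}{1-\Lambda}.
\]
If $m\ge2$ and $\Lambda\ge\frac1{m+2}$, then
\[
\Psi<1-\frac4{3(m+2)}-\frac m{m+1}\le0.
\]

In the remaining cases Lemma \ref{levi} applies. By Lemma \ref{alg}(b) we have $F_i\ge F_1$ and $F_i(\kappa_i-\mu)\le F_1(\kappa_1-\mu)$. So (\ref{CS}) gives
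\[
\ip{Bu}{Fu}^2\le\frac{\kappa_1-\mu}{F_1}|u|_F^2\cdot F_1(\kappa_1-\mu)|u|_F^2\le\mu^2\eta^2|u|_F^4.
\]
Thus $y\le\eta$. Hence $\Lambda\ge\frac y{1+2y}$ and $\frac\Lambda{1-\Lambda}\ge\frac y{1+y}$. Since $(2+y)^2\ge3(1+2y)$,
\[
\Psi\le y-y^2-\frac y{1+y}=-\frac{y^3}{1+y}<0.
\]
So $\Phi$ is negative definite, contradicting (\ref{last}).

Therefore $\mu=1$, that is, $h\ge g$. Since $\tr F(A-1)=1-\tr F\le0$ and $F>0$, we get $A=1$. Then $h-g\ge0$ forces $b=0$, and Lemma \ref{model} completes the proof.
\end{proof}

\section{Star-shaped domains in $\C^2$}

Let $m=1$ and $K_1=1$, with no convexity assumption. Then $L=1$ and $F=1/2$, and (\ref{div}) still holds. Let $\pm a$ be the eigenvalues of $B$, and let $s=\ip x\nu$ be the support function.

\begin{lemma}\label{int}
With $\mathcal D=\int_M(1-s)$ we have
\[
\int_Ms(|b|^2-a^2)=5\mathcal D,\qquad\int_M\Big((2s-1)a^2+\frac12|b|^2\Big)=-2\mathcal D.
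\]
\end{lemma}

\begin{proof}
Put $\gamma=c-1$. Then $\sigma_1(h)=3+\gamma$ and $\sigma_2(h)=3+2\gamma-a^2-|b|^2$. The classical Minkowski formulas $\int s\sigma_1(h)=3|M|$ and $\int s\sigma_2(h)=\int\sigma_1(h)$ become
\begin{equation}\label{mink}
\int_Ms\gamma=3\mathcal D,\qquad\int_M\gamma=3\mathcal D-\int_Ms(a^2+|b|^2).
\end{equation}
Let $W=\nabla_TT=Jb$. By (\ref{dT}), $\operatorname{div}T=0$. The Ricci identity and the Gauss equation then give
\begin{equation}\label{W}
\operatorname{div}W=\operatorname{Ric}(T,T)+\tr(JAJA)=2\gamma+2a^2-|b|^2.
\end{equation}
We have $\nabla s=hx^\top$ and $\nabla^2_{X,X}s=\nabla h(X,X,x^\top)+h(X,X)-s|hX|^2$. Hence, by (\ref{div}),
\[
\cL s=1-s\big(1+a^2+\tfrac12|b|^2\big).
\]
On the other hand $2\cL s=\Delta s-T(Ts)+3Ws$, so $\int\cL s=-\frac32\int s\operatorname{div}W$. With (\ref{W}) and the first formula in (\ref{mink}), this gives the first identity.

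The second formula in (\ref{mink}) now reads $\int\gamma=-2\mathcal D-2\int sa^2$, while (\ref{W}) gives $\int\gamma=\int(\frac12|b|^2-a^2)$. Comparing them proves the second identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{star}]
Martino and Montanari \cite{MaM} proved that $\int_MK_1^{-1}\ge4|\Omega|$ for every smooth bounded domain in $\C^2$ with $K_1>0$. Since $\int_Ms=4|\Omega|$, this means $\mathcal D\ge0$. As $s\ge1/2$, the second identity in Lemma \ref{int} gives $\mathcal D=0$ and $b=0$. The first then gives $a=0$, and Lemma \ref{model} applies.
\end{proof}

\section{Some open problems}

The Alexandrov problem for general domains remains open. The next case to understand seems to be the following.

\begin{problem}
Is every smooth bounded star-shaped domain in $\C^{m+1}$ with constant $K_k$ a ball?
\end{problem}

The tube of Section 2 has $s=1/2$, $a=1$ and $b=0$, so the second integrand in Lemma \ref{int} vanishes on it. This suggests that going below $1/2$ in Theorem \ref{star} requires a further idea.

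It would also be interesting to have a parabolic version of Lemma \ref{key}.

\begin{problem}
Does the flow by the trace of the Levi form, introduced by Huisken and Klingenberg \cite{HK}, contract every closed strictly convex hypersurface in $\C^{m+1}$ to a round point?
\end{problem}

\end{document}
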